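\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HH}{H}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\gl}{\mathfrak{gl}}
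\newcommand{\mm}{\mathfrak{m}}

\title{Purity and quadratic presentations for all finite covers\\ of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an arbitrary finite-index subgroup of the mapping class group of a closed surface of genus $g \geq 4$. We prove that the second cohomology of $\Gamma$ with coefficients in any polarizable variation of Hodge structure is pure. Kabanov and Hain had treated local systems coming from the symplectic group, and the bound on $g$ is sharp. We deduce that the completion of $\Gamma$ relative to any such variation is quadratically presented and that the representation varieties of $\Gamma$ have quadratic singularities at the corresponding points. We also determine which classes in $\HH^2(\Gamma;\Z)$ come from the Picard group when $\Gamma$ is torsion-free. The proof uses complete curves in the moduli space of genus $g-1$.
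\end{abstract}

\section{Introduction}

Each finite-index subgroup $\Gamma$ of the mapping class group $\Mod_g$ determines a finite cover $\M_g(\Gamma)$ of the moduli space of curves. For the level $L$ subgroups, the low-dimensional topology of these covers is well understood. Putman \cite{PutmanSecond, PutmanPicard} computed the second cohomology for $g \geq 5$ (integrally when $4 \nmid L$) and identified it with the Picard group.

Those arguments depend on the subgroup containing the Torelli group. There is no known classification of the finite-index subgroups of $\Mod_g$, and few theorems apply to all of them. One that does is a theorem of Boggi on quotients of the curve complex; see \cite{PutmanBoggi}. In this paper we prove a theorem about the second cohomology of every finite-index subgroup, allowing very general twisted coefficients.

\paragraph{Purity.}
By a {\em variation} we will mean a polarizable variation of real Hodge structure. Variations on $\M_g(\Gamma)$ include the local systems given by orthogonal representations of $\Gamma$ and the homology of finite unbranched covers of the universal curve (the {\em higher Prym representations}). The class of variations is closed under tensor products and duals.

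If $\V$ is a variation of weight $w$, then $\HH^k(\Gamma;\V)$ carries a mixed Hodge structure with weights at least $k+w$. On a compact variety the weight would be exactly $k+w$. Higher weights measure the contribution of the boundary. Our main theorem says that there is no such contribution through degree $2$.

\begin{maintheorem}[Purity]
\label{theorem:pure}
Let $g \geq 4$, let $\Gamma < \Mod_g$ have finite index, and let $\V$ be a variation of weight $w$ on $\M_g(\Gamma)$. Then $\HH^k(\Gamma;\V)$ is pure of weight $k+w$ for $k \leq 2$.
\end{maintheorem}

\begin{remark}
The cases $k \leq 1$ are easy, and the content is the case $k=2$. Kabanov \cite{Kabanov} proved this case for $\Gamma = \Mod_g$ when $g \geq 6$ and $\V$ comes from an algebraic representation of $\Sp_{2g}$.
\end{remark}

\paragraph{Relative completions.}
Let $R$ be the Zariski closure of the monodromy group of $\V$. This is a reductive group. The {\em completion of $\Gamma$ relative to $\V$} is the universal extension $\G$ of $R$ by a prounipotent group to which the map $\Gamma \rightarrow R$ lifts. Write $\uu(\Gamma,\V)$ for the complexified Lie algebra of its prounipotent radical. This Lie algebra governs the representations of $\Gamma$ that are iterated extensions of representations of $R$.

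A pronilpotent Lie algebra $\uu$ is {\em quadratically presented} if it is the quotient of the completed free Lie algebra on $\HH_1(\uu)$ by a closed ideal generated in degree $2$.

\begin{maintheorem}[Quadratic presentations]
\label{theorem:quadratic}
For $g$, $\Gamma$ and $\V$ as in Theorem \ref{theorem:pure}, the Lie algebra $\uu(\Gamma,\V)$ is quadratically presented.
\end{maintheorem}

\noindent
Taking $\V$ to be trivial, we see that every finite-index subgroup of $\Mod_g$ is $1$-formal.

\begin{remark}
For the standard representation $\Mod_g \rightarrow \Sp_{2g}$, this is the theorem behind Hain's presentation of the Torelli Lie algebra. He proved it for $g \geq 6$ in \cite{HainInfinitesimal} using Kabanov's work, and for $g \geq 4$ in \cite{HainGenus3} by computing the relations.
\end{remark}

\begin{remark}
Hain also showed in \cite{HainGenus3} that this Lie algebra is not quadratically presented when $g=3$. Since we derive Theorem \ref{theorem:quadratic} from Theorem \ref{theorem:pure} without using the genus, both theorems are false for $g=3$.
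\end{remark}

\paragraph{Representation varieties.}
Goldman and Millson \cite{GoldmanMillson} proved that for the fundamental group of a compact K\"ahler manifold, the representation variety has quadratic singularities at points coming from variations of Hodge structure. The same holds for mapping class groups.

\begin{maintheorem}[Quadratic singularities]
\label{theorem:singular}
Let $g \geq 4$, let $\Gamma < \Mod_g$ have finite index, and let $\rho : \Gamma \rightarrow \GL_n(\C)$ be the monodromy of a polarizable complex variation of Hodge structure on $\M_g(\Gamma)$. Then the germ of the scheme $\Hom(\Gamma,\GL_n)$ at $\rho$ is analytically isomorphic to the germ at $0$ of a cone defined by homogeneous quadratic equations.
\end{maintheorem}

\noindent
This applies in particular to every finite-dimensional unitary representation of $\Gamma$.

\paragraph{Picard groups.}
Putman's theorem \cite{PutmanPicard} says that the first Chern class map is an isomorphism for the level $L$ covers when $g \geq 5$ and $4 \nmid L$. With trivial coefficients, Theorem \ref{theorem:pure} shows that for a general cover the only possible obstructions to this are holomorphic forms.

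\begin{maintheorem}[Picard groups]
\label{theorem:picard}
Let $g \geq 4$, let $\Gamma < \Mod_g$ be torsion-free of finite index, and let $\widetilde{X}$ be a smooth projective compactification of $\M_g(\Gamma)$. The image of
$$c_1 : \Pic(\M_g(\Gamma)) \longrightarrow \HH^2(\Gamma;\Z)$$
consists of the classes whose complexification has type $(1,1)$. Moreover, $c_1$ is an isomorphism if and only if $\widetilde{X}$ has no nonzero holomorphic $1$-forms or $2$-forms.
\end{maintheorem}

\paragraph{Elliptic tails.}
As in Kabanov's work, the starting point is the Satake compactification of $\M_g$. Boundary strata of codimension at least $3$ cannot affect purity in degree $2$. This leaves a single stratum, of codimension $2$, which comes from curves with an elliptic tail. Kabanov analyzes this stratum using the representation theory of $\Sp_{2g}$. We cannot do this, since we know nothing about $\Gamma$ or $\V$.

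Instead we let the component of genus $g-1$ move in a complete one-parameter family. This places the $3$-dimensional link of the stratum inside the $5$-dimensional link of an isolated singularity. The decomposition theorem forces restriction between these two links to vanish in degree $2$. Complete families exist exactly when $g-1 \geq 3$, which accounts for the bound on the genus.

\paragraph{What is not proved.}
Our results constrain $\HH^2(\Gamma;\V)$ but do not compute it, and the proof does not extend to higher degrees. They also do not decide whether $\Mod_g$ is a K\"ahler group for $g \geq 4$. They do show that the obstruction Hain used in genus $3$ vanishes for $g \geq 4$, whichever finite cover and variation one tries.

\paragraph{Outline of paper.}
In \S \ref{section:prelim} we collect the results that we quote. In \S \ref{section:links} we prove a vanishing result for links of divisors, and in \S \ref{section:tails} we apply it to elliptic tails. The four theorems are proved in \S \ref{section:proofs}.

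\paragraph{Notation.}
All varieties are over $\C$. For a line bundle $L$, we write $L^{\times}$ for the complement of the zero section and $S(L) = L^{\times}/\R_{>0}$ for the circle bundle. We often use the same symbol for a local system and its pullbacks.

\section{Preliminaries}
\label{section:prelim}

\subsection{Hodge theory}

Let $X$ be a smooth connected quasiprojective variety. Let $\V$ be a variation of weight $w$ on $X$ whose local monodromies at infinity are quasi-unipotent.

\begin{theorem}[{Saito, \cite{SaitoMixed}}]
\label{theorem:weights}
The groups $\HH^k(X;\V)$ and $\HH^k_c(X;\V)$ carry mixed Hodge structures. The first has weights at least $k+w$, and the second has weights at most $k+w$. The map $\HH^k_c(X;\V) \rightarrow \HH^k(X;\V)$ is a morphism of mixed Hodge structures, as are the maps on $\HH^k$ induced by algebraic maps.
\end{theorem}

Let $R$ and $\G$ be defined for $(\pi_1(X),\V)$ as in the introduction, and let $\uu$ be the Lie algebra of the prounipotent radical of $\G$. The ring $\OO(R)$ defines a local system on $X$, which is a direct limit of variations of weight $0$.

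\begin{theorem}[{Hain, \cite[\S 13]{HainMalcev}; see also \cite[\S 3]{HainModular}}]
\label{theorem:hain}
The Hopf algebra $\OO(\G)$ is a direct limit of mixed Hodge structures, compatibly with its operations. It satisfies $W_{-1}\OO(\G) = 0$ and $W_0 \OO(\G) = \OO(R)$. The natural map
$$\HH^k(\uu) \longrightarrow \HH^k(X;\OO(R))$$
from continuous Lie algebra cohomology is a morphism of direct limits of mixed Hodge structures. It is bijective for $k=1$ and injective for $k=2$.
\end{theorem}

We will need the decomposition theorem in the analytic category.

\begin{theorem}[{Saito, \cite[Theorem 5.3.1]{SaitoPolarizable} and \cite[Theorem 3.21]{SaitoMixed}}]
\label{theorem:decomposition}
Let $\Omega$ be a complex manifold, and let $\W$ be a variation with quasi-unipotent local monodromy on the complement of a divisor in $\Omega$. Let $f : \Omega \rightarrow A$ be a projective morphism of complex analytic spaces. Then $Rf_{\ast} \mathrm{IC}_{\Omega}(\W)$ is a direct sum of shifted intersection complexes of local systems on analytic subvarieties of $A$.
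\end{theorem}

\subsection{The Lefschetz theorem}

\begin{theorem}[{Goresky--MacPherson, \cite[Part II, \S 1.2]{GoreskyMacPherson}}]
\label{theorem:lefschetz}
Let $X$ be a smooth connected variety of dimension $n$, and let $\phi : X \rightarrow \mathbb{P}^m$ be a morphism with finite fibers. If $\Lambda$ is a general linear subspace of codimension $c < n$, then the pair $(X,\phi^{-1}(\Lambda))$ is $(n-c)$-connected.
\end{theorem}

\noindent
Consequently, for any local system, restriction to $\phi^{-1}(\Lambda)$ is injective on $\HH^k$ for $k \leq n-c$.

\subsection{Dehn twists}

The following is well known (see \cite{AramayonaSouto}). We include the short proof.

\begin{lemma}
\label{lemma:twist}
Let $g \geq 3$, let $\Gamma < \Mod_g$ have finite index, and let $\rho : \Gamma \rightarrow \GL_n(\C)$ be a representation. Then $\rho$ takes every multitwist in $\Gamma$ to a quasi-unipotent matrix.
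\end{lemma}
\begin{proof}
After inducing, we can assume that $\Gamma = \Mod_g$. A product of commuting quasi-unipotent matrices is quasi-unipotent, so it suffices to treat one Dehn twist $T_{\gamma}$. Cutting along $\gamma$ leaves a component of genus at least $2$. Its mapping class group $H$ has finite abelianization \cite{Korkmaz}, and $T_{\gamma}$ is the image of a central element of $H$. Thus $H$ preserves each generalized eigenspace of $\rho(T_{\gamma})$, and acts on its determinant through a finite group. The corresponding eigenvalue is therefore a root of unity.
\end{proof}

Every local monodromy at infinity of $\M_g(\Gamma)$ has a power that is a multitwist. Theorem \ref{theorem:weights} therefore applies to every variation on $\M_g(\Gamma)$ when $\Gamma$ is torsion-free. For general $\Gamma$, choose a torsion-free finite-index normal subgroup $\Gamma_0$. Then
$$\HH^k(\Gamma;\V) = \HH^k(\Gamma_0;\V)^{\Gamma/\Gamma_0},$$
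and this defines the mixed Hodge structure on the left side.

\section{Links of divisors}
\label{section:links}

In this section, $Y$ is a complex manifold and $D \subset Y$ is a smooth closed divisor with normal bundle $\nu$. Neither is assumed to be compact. Fix a variation $\V$ on $Y \setminus D$ whose local monodromy about $D$ is unipotent.

Let $\widehat{Y}$ be the real oriented blow-up of $Y$ along $D$. It is a manifold with interior $Y \setminus D$ and boundary $S(\nu)$. The local system $\V$ extends uniquely to $\widehat{Y}$. Let $\V^0$ denote its restriction to $S(\nu)$, and also the pullback of this restriction to $\nu^{\times}$. For any map $h : Z \rightarrow D$, we get a map
$$r_Z : \HH^2(Y \setminus D;\V) = \HH^2(\widehat{Y};\V) \longrightarrow \HH^2(S(h^{\ast}\nu);\V^0).$$
Our goal is the following.

\begin{proposition}
\label{proposition:vanish}
Let $P$ be a smooth connected projective surface, and let $h : P \rightarrow D$ be a holomorphic map such that $h^{\ast}\nu^{-1}$ is ample. Then $r_C = 0$ for every smooth connected projective curve $C \subset P$.
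\end{proposition}

\subsection{Passing to the normal bundle}

The first lemma is a standard consequence of Schmid's nilpotent orbit theorem.

\begin{lemma}
\label{lemma:limit}
There is a neighborhood $U$ of the zero section of $\nu$ such that $\V^0$ underlies a variation on $U \cap \nu^{\times}$.
\end{lemma}
\begin{proof}
Fix a polarization of $\V$. Choose coordinates $(s,y)$ on a polydisc in $Y$ in which $D = \{s=0\}$, and write $s = e^{2\pi i z}$. Let $e^N$ be the local monodromy and let $\Phi(z,y)$ be the period map, so that $\Phi(z+1,y) = e^N \Phi(z,y)$. The nilpotent orbit theorem \cite[Theorem 4.12]{Schmid} gives the following.
\begin{itemize}
\item The map $\Psi(s,y) = e^{-zN}\Phi(z,y)$ to the compact dual of the period domain extends holomorphically over $s=0$.
\item The filtration $\Phi^0(z,y) = e^{zN}\Psi(0,y)$ lies in the period domain once $\operatorname{Im} z$ is large, locally uniformly in $y$.
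\end{itemize}
Use $ds$ as a fiber coordinate on $\nu$. Then $\Phi^0$ defines a holomorphic filtration of the flat bundle attached to $\V^0$. We have
$$\Phi^0(z,y) = \lim_{t \rightarrow \infty} e^{-itN}\Phi(z+it,y)$$
locally uniformly. Each map on the right satisfies Griffiths transversality, so $\Phi^0$ does too.

It remains to see that these filtrations glue. If $s' = us$ is another local equation for $D$, then $\Psi$ is replaced by $\exp(-\frac{\log u}{2\pi i}N)\Psi$. On $\nu^{\times}$, the coordinate $z$ is replaced by $z + \frac{\log u(0,y)}{2 \pi i}$. These two changes cancel in $\Phi^0$.
\end{proof}

\subsection{Negative line bundles}

The next lemma is the usual consequence of the decomposition theorem for an isolated singularity.

\begin{lemma}
\label{lemma:cone}
Let $P$ be a smooth connected projective variety of dimension $n-1 \geq 1$, and let $L$ be a line bundle on $P$ with $L^{-1}$ ample. Let $\Omega \subset L$ be an open disc bundle, and let $j : \Omega^{\times} \rightarrow \Omega$ be the inclusion of the complement of the zero section. Let $\W$ be a variation on $\Omega^{\times}$ with unipotent monodromy about the zero section. Then the map
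$$\HH^k(\Omega;j_{\ast}\W) \longrightarrow \HH^k(\Omega^{\times};\W)$$
is surjective for $k < n$ and zero for $k \geq n$.
\end{lemma}
\begin{proof}
The morphism $f : L \rightarrow \Spec \bigoplus_{m \geq 0} \HH^0(P;L^{-m})$ is projective. It contracts the zero section to a point $v$ and is an isomorphism elsewhere. Set $A = f(\Omega)$, and let $j' : \Omega^{\times} \rightarrow A$ be the inclusion.

The zero section is a smooth divisor, so $\mathrm{IC}_{\Omega}(\W) = j_{\ast}\W[n]$. Theorem \ref{theorem:decomposition} gives
$$Rf_{\ast}(j_{\ast}\W) \cong \mathrm{IC}_A(\W)[-n] \oplus K,$$
where $K$ is supported at $v$. Also, $\mathrm{IC}_A(\W)[-n] = \tau_{<n} Rj'_{\ast}\W$.

Neither group in the lemma changes when the radius of $\Omega$ shrinks. The map between them is therefore the map on $k^{\text{th}}$ cohomology stalks at $v$ induced by the adjunction morphism
$$Rf_{\ast}(j_{\ast}\W) \longrightarrow Rj'_{\ast}\W.$$
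This morphism vanishes on $K$. On the other summand it is, up to an automorphism of $\W$, the canonical map out of the truncation $\tau_{<n}$. The lemma follows.
\end{proof}

\subsection{The proof of Proposition \ref{proposition:vanish}}

Let $\Omega$ be a disc bundle in $h^{\ast}\nu$, and let $\Omega_C$ be its restriction to $C$. Since $P$ is compact, Lemma \ref{lemma:limit} lets us choose the radius so that $\V^0$ pulls back to a variation on $\Omega^{\times}$.

The stalk of $j_{\ast}\V^0$ at a point of the zero section is the space of invariants of the local monodromy. Formation of this sheaf thus commutes with restriction to $\Omega_C$, and we have a commutative diagram
$$\begin{CD}
\HH^2(\Omega;j_{\ast}\V^0) @>>> \HH^2(\Omega^{\times};\V^0) \\
@VVV @VVV \\
\HH^2(\Omega_C;j_{\ast}\V^0) @>>> \HH^2(\Omega_C^{\times};\V^0).
\end{CD}$$
Lemma \ref{lemma:cone} with $n=3$ shows that the top arrow is surjective. The same lemma with $n=2$ shows that the bottom arrow is zero. Hence the right arrow is zero. The map $r_C$ is the composition of $r_P$ with this arrow, so $r_C=0$. \qed

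\section{Curves with an elliptic tail}
\label{section:tails}

Fix $g \geq 4$ and a finite-index subgroup $\Gamma$ of the level $3$ subgroup $\Mod_g(3)$. Then $X = \M_g(\Gamma)$ is a smooth quasiprojective variety of dimension $3g-3$. See \cite{HarrisMorrison} for background on stable curves.

\subsection{A partial compactification}

Let $\overline{X}$ be the normalization of the coarse Deligne--Mumford compactification in the function field of $X$. This is a projective variety containing $X$. Let
$$\Delta = \M_{g-1,1} \times \M_{1,1}$$
be the stack of curves $C \cup_x E$ obtained by gluing a point $x$ of a smooth curve $C$ of genus $g-1$ to the origin of an elliptic curve $E$. Let $D \subset \overline{X}$ be the locus lying over $\Delta$, and set $Y = X \cup D$. This is an open subset of $\overline{X}$.

\begin{lemma}
\label{lemma:smooth}
The variety $Y$ is smooth, $D$ is a smooth divisor in it, and $D \rightarrow \Delta$ is finite \'etale. On each component of $D$, some positive power of the normal bundle $\nu$ is the pullback of the line bundle on $\Delta$ with fiber $T_x C \otimes T_0 E$.
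\end{lemma}
\begin{proof}
A stable curve of compact type has no nontrivial automorphism acting trivially on the $3$-torsion of its Jacobian. So if $\Gamma = \Mod_g(3)$, then $Y$ is a fine moduli space, and it is finite \'etale over the stack $\M_g \cup \Delta$. In this case the lemma follows from the deformation theory of a node.

In general, $Y$ is a normal finite cover of this smooth variety, branched only along a smooth divisor. Such a cover is locally of the form $(s,y) \mapsto (s^e,y)$, and all the assertions follow.
\end{proof}

\subsection{The Satake map}

The Torelli map extends to a morphism from the Deligne--Mumford compactification to the Satake compactification of $\mathcal{A}_g$ \cite{Namikawa}. It takes a stable curve to the product of the Jacobians of the components of its normalization. Composing with a projective embedding, we get a morphism $\phi : \overline{X} \rightarrow \mathbb{P}^m$.

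By Torelli's theorem, $\phi|_X$ has finite fibers. The fibers of $\phi|_D$ are obtained by fixing the isomorphism classes of $C$ and $E$. They are smooth projective curves, and we call their connected components {\em tail curves}. In particular,
$$\dim \phi(D) = (3g-6)+1 = 3g-5.$$

\begin{lemma}
\label{lemma:dimension}
We have $\dim \phi(\overline{X} \setminus Y) \leq 3g-6$.
\end{lemma}
\begin{proof}
Consider a stratum of singular stable curves. Let $g_1,\ldots,g_r$ be the positive genera of the components of the normalization, and suppose that $t$ of them equal $1$. The image of the stratum has dimension $d = \sum (3g_i-3) + t$.

If $r \geq 3$, then $d \leq 3g-2r \leq 3g-6$. If $r=0$, then $d=0$. If $r=1$, then $g_1 \leq g-1$, so again $d \leq 3g-6$. If $r=2$, then $d > 3g-6$ forces $\{g_1,g_2\} = \{1,g-1\}$. In this last case the dual graph is a tree, stability rules out rational components, and the stratum is $\Delta$.
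\end{proof}

\subsection{Links of tail curves}

The following is where the assumption $g \geq 4$ is essential.

\begin{proposition}
\label{proposition:tail}
Let $\V$ be a variation on $X$ with unipotent monodromy about $D$. Then $r_Z = 0$ for every tail curve $Z$.
\end{proposition}
\begin{proof}
Let $Z$ lie over the pair $(C,E)$. Since $g-1 \geq 3$, the boundary of the Satake compactification of $\M_{g-1}$ has codimension at least $2$. Intersecting general hyperplanes through $[C]$, we get a complete curve through $[C]$ in the coarse moduli space. After adding a level structure and normalizing, this gives a smooth family $\mathcal{C} \rightarrow B$ over a smooth connected projective curve. The family is not isotrivial, and $C$ is one of its fibers. By Arakelov's theorem \cite{Arakelov}, the relative canonical bundle $\omega_{\mathcal{C}/B}$ is ample on the surface $\mathcal{C}$.

Attaching the fixed elliptic curve $E$ at a variable point gives a morphism $\mathcal{C} \rightarrow \Delta$. The fiber product $\mathcal{C} \times_{\Delta} D$ is finite \'etale over $\mathcal{C}$. The preimage of $C$ in it is a smooth curve, which maps onto the fiber of $\phi|_D$ containing $Z$. Choose a component $C'$ of this curve that maps onto $Z$. Let $P$ be the component of $\mathcal{C} \times_{\Delta} D$ containing $C'$, and let $h : P \rightarrow D$ be the projection.

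Since $E$ is fixed, Lemma \ref{lemma:smooth} shows that a positive power of $h^{\ast}\nu^{-1}$ is the pullback of $\omega_{\mathcal{C}/B}$ along the finite map $P \rightarrow \mathcal{C}$. Thus $h^{\ast}\nu^{-1}$ is ample, and Proposition \ref{proposition:vanish} gives $r_{C'} = 0$.

Finally, $S(h^{\ast}\nu|_{C'}) \rightarrow S(\nu|_Z)$ is a map of nonzero degree between closed connected oriented $3$-manifolds. By Poincar\'e duality, it is injective on cohomology with coefficients in $\V^0$. Hence $r_Z = 0$.
\end{proof}

\section{The proofs of the main theorems}
\label{section:proofs}

\subsection{The proof of Theorem \ref{theorem:pure}}

\begin{step}
We can assume that $\Gamma < \Mod_g(3)$ and that $\V$ has unipotent monodromy about $D$.
\end{step}

Restriction to a finite-index subgroup is an injective morphism of mixed Hodge structures, so we are free to shrink $\Gamma$. A finitely generated subgroup of $\GL_n(\C)$ has a finite-index subgroup in which no element has a nontrivial root of unity as an eigenvalue \cite[Theorem 6.11]{Raghunathan}. The monodromies about $D$ are powers of Dehn twists, so the claim follows from Lemma \ref{lemma:twist}. From now on we use the notation of \S \ref{section:tails}.

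\begin{step}
The theorem holds for $k \leq 1$.
\end{step}

A general linear subspace of codimension $3g-4$ misses $\phi(\overline{X} \setminus X)$. Its preimage is thus a smooth projective curve in $X$. By Theorem \ref{theorem:lefschetz}, the group $\HH^k(X;\V)$ injects into the cohomology of this curve, which is pure by Theorem \ref{theorem:weights}.

\begin{step}
The theorem holds for $k=2$.
\end{step}

Let $\Lambda \subset \mathbb{P}^m$ be a general linear subspace of codimension $3g-5$. Set $\overline{T} = \phi^{-1}(\Lambda)$ and $T = \overline{T} \cap X$. By Lemma \ref{lemma:dimension}, the projective variety $\overline{T}$ is contained in $Y$. Bertini's theorem, applied to $Y$ and to $D$, shows that $\overline{T}$ is a smooth surface meeting $D$ transversely. The set $\Lambda \cap \phi(D)$ is finite, so $\overline{T} \cap D$ is a disjoint union of tail curves $Z_1,\ldots,Z_{\ell}$.

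By transversality, the closure $\widehat{T}$ of $T$ in $\widehat{Y}$ is a compact manifold with interior $T$ and boundary $\bigsqcup_i S(\nu|_{Z_i})$. The pair $(\widehat{T},\partial \widehat{T})$ gives an exact sequence
$$\HH^2_c(T;\V) \longrightarrow \HH^2(T;\V) \longrightarrow \bigoplus_{i=1}^{\ell} \HH^2(S(\nu|_{Z_i});\V^0).$$
Take $\alpha \in \HH^2(X;\V)$. The image of $\alpha|_T$ in the last term is $(r_{Z_i}(\alpha))_i$, which vanishes by Proposition \ref{proposition:tail}. So $\alpha|_T$ comes from $\HH^2_c(T;\V)$, and Theorem \ref{theorem:weights} shows that it lies in $W_{w+2}\HH^2(T;\V)$.

By Theorem \ref{theorem:lefschetz}, the restriction map $\HH^2(X;\V) \rightarrow \HH^2(T;\V)$ is injective. Morphisms of mixed Hodge structures are strict, so $\alpha \in W_{w+2}\HH^2(X;\V)$. All weights of $\HH^2(X;\V)$ are at least $w+2$, so this group is pure. \qed

\subsection{The proof of Theorem \ref{theorem:quadratic}}
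\label{section:quadratic}

The passage from purity to a presentation follows Hain \cite{HainInfinitesimal}.

We first replace the orbifold $\M_g(\Gamma)$ with a variety. Let $\Gamma_0$ be a torsion-free finite-index normal subgroup of $\Gamma$, and set $G = \Gamma/\Gamma_0$. Choose a complex representation of $G$ such that the locus $U$ on which $G$ acts freely has complement of codimension at least $3$. Then
$$X = (\M_g(\Gamma_0) \times U)/G$$
is a smooth quasiprojective variety with fundamental group $\Gamma$. In degrees at most $2$, its cohomology with coefficients in a variation pulled back from $\M_g(\Gamma)$ agrees with that of $\Gamma$ as a mixed Hodge structure.

The local system $\OO(R)$ is a direct limit of such variations of weight $0$. Theorems \ref{theorem:pure} and \ref{theorem:hain} thus show that $\HH^k(\uu)$ is pure of weight $k$ for $k=1,2$.

Now extend scalars to $\C$. Deligne's splitting of the weight filtration \cite[\S 1.2]{Deligne} is functorial and compatible with tensor products. It makes $\OO(\G)$ into a nonnegatively graded Hopf algebra whose degree $0$ part is $\OO(R)$. Projection onto this part defines a section $R \rightarrow \G$, and the action of $\C^{\ast}$ given by the grading fixes this section. We obtain
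$$\G = R \ltimes \exp(\uu) \quad \text{and} \quad \uu = \prod_{m \geq 1} \uu_m,$$
where $\uu_m$ has weight $-m$, each $\uu_m$ is $R$-invariant, and $[\uu_m,\uu_{m'}] \subset \uu_{m+m'}$.

Since $\HH_1(\uu)$ is concentrated in degree $1$, the subspace $\uu_1$ topologically generates $\uu$. Let $\mathfrak{f}$ be the completed free Lie algebra on $\uu_1$, and let $\mathfrak{r}$ be the kernel of $\mathfrak{f} \rightarrow \uu$. Hopf's formula gives a graded isomorphism
$$\mathfrak{r}/\overline{[\mathfrak{f},\mathfrak{r}]} \cong \HH_2(\uu).$$
The right side is concentrated in degree $2$. By induction on the degree, $\mathfrak{r}$ is generated as a closed ideal by its degree $2$ part. \qed

\subsection{The proof of Theorem \ref{theorem:singular}}

The representation $\rho \oplus \overline{\rho}$ is the complexified monodromy of a variation $\V$. Let $R$, $\G$ and $\uu$ be as in \S \ref{section:quadratic}, taken over $\C$. Then $\rho$ factors through $R$. Choose an $R$-invariant complement $\mathfrak{c}$ to $\gl_n^R$ in $\gl_n$.

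Let $A$ be an Artin local $\C$-algebra with maximal ideal $\mm$ and residue field $\C$. A deformation of $\rho$ over $A$ is the same thing as a lift of $\Gamma \rightarrow R$ to $R \ltimes \exp(\gl_n \otimes \mm)$. By the universal property of $\G$, this is in turn the same as a homomorphism
$$\G \longrightarrow R \ltimes \exp(\gl_n \otimes \mm)$$
over $R$.

Since $R$ is reductive, any section of $R \ltimes \exp(\gl_n \otimes \mm) \rightarrow R$ is conjugate to the standard one under $\exp(\gl_n \otimes \mm)$. The stabilizer of the standard section is $\exp(\gl_n^R \otimes \mm)$, so there is a unique conjugating element in $\exp(\mathfrak{c} \otimes \mm)$. Deformations over $A$ therefore correspond, naturally in $A$, to pairs consisting of
\begin{itemize}
\item an element of $\mathfrak{c} \otimes \mm$, and
\item a continuous $R$-equivariant Lie algebra homomorphism $\uu \rightarrow \gl_n \otimes \mm$.
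\end{itemize}

The presentation in \S \ref{section:quadratic} is $R$-equivariant. A homomorphism as in the second item is thus an element of
$$\Hom_R^{\mathrm{cts}}(\uu_1,\gl_n) \otimes \mm \cong \HH^1(\Gamma;\gl_n) \otimes \mm$$
that kills the quadratic relations. These conditions are homogeneous quadratic equations, independent of $A$. They define a cone $Q$ in the finite-dimensional space $\HH^1(\Gamma;\gl_n)$.

We conclude that $\Hom(\Gamma,\GL_n)$ at $\rho$ and $\mathfrak{c} \times Q$ at $0$ have isomorphic completed local rings. By Artin's theorem \cite{Artin}, the analytic germs are isomorphic. \qed

\subsection{The proof of Theorem \ref{theorem:picard}}

Set $X = \M_g(\Gamma)$. The image of $\HH^k(\widetilde{X};\Q)$ in $\HH^k(X;\Q)$ is $W_k\HH^k(X;\Q)$ \cite[Corollaire 3.2.17]{Deligne}. By Theorem \ref{theorem:pure}, restriction is therefore surjective for $k=1,2$. For $k=2$ its kernel is spanned by the classes of boundary divisors, so $\HH^2(X)$ and $\HH^2(\widetilde{X})$ have the same $(2,0)$-part.

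Algebraic line bundles on $X$ extend to $\widetilde{X}$, so their Chern classes have type $(1,1)$. Conversely, let $\alpha \in \HH^2(X;\Z)$ have type $(1,1)$. Polarizable Hodge structures are semisimple, so $\alpha$ lifts to a rational $(1,1)$-class on $\widetilde{X}$. By the Lefschetz $(1,1)$ theorem, $m\alpha = c_1(L)$ for some $m \geq 1$ and $L \in \Pic(X)$.

The Kummer sequence embeds $\Pic(X)/m$ in $\HH^2(X;\Z/m)$, so $L = M^{\otimes m}$ for some $M \in \Pic(X)$. Then $\alpha - c_1(M)$ is torsion. Torsion classes come from algebraic line bundles \cite[\S 2]{PutmanPicard}, so $\alpha$ lies in the image of $c_1$. This proves the first assertion. It also shows that $c_1$ is surjective exactly when $\widetilde{X}$ has no holomorphic $2$-forms.

If $\widetilde{X}$ has no holomorphic $1$-forms, then $\HH^1(X;\Z) = 0$, and $c_1$ is injective by a theorem of Hain (see \cite[\S 2.3]{PutmanPicard}). Otherwise $\Pic^0(\widetilde{X})$ is uncountable. The kernel of $\Pic(\widetilde{X}) \rightarrow \Pic(X)$ is finitely generated, so in this case $c_1$ is not injective. \qed

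\begin{thebibliography}{99}

\bibitem{Arakelov}
S. Ju. Arakelov, Families of algebraic curves with fixed degeneracies, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 1269--1293.

\bibitem{AramayonaSouto}
J. Aramayona and J. Souto, Rigidity phenomena in the mapping class group, in {\em Handbook of Teichm\"uller theory, Vol. VI}, Eur. Math. Soc., 2016.

\bibitem{Artin}
M. Artin, On the solutions of analytic equations, Invent. Math. 5 (1968), 277--291.

\bibitem{Deligne}
P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{GoldmanMillson}
W. Goldman and J. Millson, The deformation theory of representations of fundamental groups of compact K\"ahler manifolds, Publ. Math. IH\'ES 67 (1988), 43--96.

\bibitem{GoreskyMacPherson}
M. Goresky and R. MacPherson, {\em Stratified Morse theory}, Springer, 1988.

\bibitem{HainInfinitesimal}
R. Hain, Infinitesimal presentations of the Torelli groups, J. Amer. Math. Soc. 10 (1997), 597--651.

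\bibitem{HainMalcev}
R. Hain, The Hodge de Rham theory of relative Malcev completion, Ann. Sci. \'Ecole Norm. Sup. 31 (1998), 47--92.

\bibitem{HainGenus3}
R. Hain, Genus 3 mapping class groups are not K\"ahler, J. Topol. 8 (2015), 213--246. arXiv:1305.2052.

\bibitem{HainModular}
R. Hain, The Hodge--de Rham theory of modular groups, in {\em Recent advances in Hodge theory}, Cambridge Univ. Press, 2016. arXiv:1403.6443.

\bibitem{HarrisMorrison}
J. Harris and I. Morrison, {\em Moduli of curves}, Springer, 1998.

\bibitem{Kabanov}
A. Kabanov, The second cohomology with symplectic coefficients of the moduli space of smooth projective curves, Compositio Math. 110 (1998), 163--186. arXiv:alg-geom/9611004.

\bibitem{Korkmaz}
M. Korkmaz, Low-dimensional homology groups of mapping class groups: a survey, Turkish J. Math. 26 (2002), 101--114.

\bibitem{Namikawa}
Y. Namikawa, On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform, Nagoya Math. J. 52 (1973), 197--259.

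\bibitem{PutmanSecond}
A. Putman, The second rational homology group of the moduli space of curves with level structures, Adv. Math. 229 (2012), 1205--1234.

\bibitem{PutmanPicard}
A. Putman, The Picard group of the moduli space of curves with level structures, Duke Math. J. 161 (2012), 623--674. arXiv:0908.0555.

\bibitem{PutmanBoggi}
A. Putman, The rational homology of quotients of the curve complex, preprint, 2026. arXiv:2610.10775.

\bibitem{Raghunathan}
M. S. Raghunathan, {\em Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{SaitoPolarizable}
M. Saito, Modules de Hodge polarisables, Publ. Res. Inst. Math. Sci. 24 (1988), 849--995.

\bibitem{SaitoMixed}
M. Saito, Mixed Hodge modules, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{Schmid}
W. Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973), 211--319.

\end{thebibliography}

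\end{document}
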